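# Non-integral Dehn surgery is finite-to-one away from homology spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed 3-manifold with nontrivial first homology is obtained by non-integral Dehn surgery on only finitely many knots in $S^3$. We also prove that, in each genus, only finitely many hyperbolic knots have an exceptional $p/q$-surgery with $|p|,q\ge2$. As an application, a knot of determinant other than 1 has only finitely many unknotting crossing changes, up to symmetry.

## 1. Introduction

How many knots can yield the same 3-manifold by surgery?

For integer slopes there can be infinitely many. This was shown by Osoinach [Os] and Teragaito [Te], and for every integer slope by Abe, Jong, Luecke and Osoinach [AJLO]. Hayden, Piccirillo and Wakelin [HPW] showed that the surgery map is not injective for any rational slope.

Finiteness was known in the following cases.

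- Gainullin [Ga], improving on Lackenby and Purcell [LP], proved it for alternating knots.
- Cooper and Lackenby [CL] proved it for hyperbolic knots and slopes $p/q$ with $q>22$. Their method needs the slope to be long on the cusp.
- Results on characterising slopes [La3, Mc] give uniqueness when the slope is complicated enough relative to a given knot.

Half-integral slopes can be short, and even exceptional [EM]. We prove finiteness for all knots and all denominators $q\ge2$.

**Theorem A.** *Let $Y$ be a closed orientable 3-manifold with $H_1(Y;\mathbb Z)\ne0$. Only finitely many knots in $S^3$ have a non-integral surgery homeomorphic to $Y$.*

By [AJLO], non-integrality cannot be dropped.

**Theorem B.** *For each $g$, only finitely many hyperbolic knots of genus at most $g$ have a non-hyperbolic $p/q$-surgery with $|p|,q\ge2$.*

The genus bound is necessary, by [EM]. Theorem B covers small Seifert fibred surgeries, which are conjectured always to be integral.

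**Corollary C.** *Let $k$ be a knot with determinant other than 1. Up to homeomorphisms of $(S^3,k)$, only finitely many crossing circles unknot $k$.*

Coward and Lackenby [CwL] conjectured finiteness up to isotopy for all knots, and proved it in genus one. A hyperbolic knot has finite symmetry group, so Corollary C proves their conjecture for hyperbolic knots of determinant other than 1.

We do not treat the slopes $\pm1/q$, because Lemma 5.2 needs $|p|\ge2$. The proof is not effective.

**Outline.** The mapping cone formula bounds the genus when $q\ge 2$. An infinite family of hyperbolic knots of bounded genus has a geometric limit $M$ based at the cusp, possibly with infinitely generated fundamental group. We fill this cusp along the meridian and along $p/q$. The first filling cannot satisfy a linear isoperimetric inequality, since it is a limit of 3-spheres. Sutured manifold theory then forces the second filling to satisfy one. The gluing argument is in the spirit of [BF] and [BMNS].

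All 3-manifolds are orientable, and we pass to subsequences freely. We use geometrisation, tameness, and the loop, annulus, torus and characteristic submanifold theorems without comment.

## 2. A genus bound

**Proposition 2.1.** *Fix $Y$ and $p/q$ with $q\ge2$. The knots $K$ with $S^3_{p/q}(K)\cong Y$ have bounded genus.*

*Proof.* By mirroring, assume $p>0$. We use the mapping cone [OS] as described in [Ga, §§2–3]. Adjacent terms of the cone are also compared in [Mc].

For each $j\in\mathbb Z$ the cone contains a tower $B_j$ and a copy of $A_k^+=\mathcal T^+\oplus A_k^{\rm red}$, where $k=\lfloor j/q\rfloor$. There are maps of degree $-1$ from this copy to $B_j$ and $B_{j+p}$. On towers they are $U^{V_k}$ and $U^{V_{-k}}$.

As a graded vector space, $HF_{\rm red}(Y)$ contains all these copies of $A^{\rm red}_k$. It also contains a summand of dimension $V_{|k|}$ for all but $p$ values of $j$.

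Let $g=g(K)$. The first map on $A^+_{g-1}$ has kernel $\widehat{HFK}(K,g)\neq0$. So $V_{g-1}>0$ or $A^{\rm red}_{g-1}\ne0$. In the first case $\dim HF_{\rm red}(Y)\ge q(2g-1)-p$, which bounds $g$.

In the second case, let $b_j$ be the lowest grading of $B_j$. It is independent of $K$, and the unknot gives $b_{j+p}-b_j=2\lfloor j/q\rfloor$. Put $D_j=b_{j+1}-b_j$. Then $D_{j+p}-D_j$ equals $2$ if $q\mid j+1$, and $0$ otherwise. Hence
$$D_{j+pq}=D_j+2.$$
Since $q\ge2$, the group $A_{g-1}^{\rm red}$ occurs both at $j=q(g-1)$ and at $j+1$. So $D_{q(g-1)}$ is a difference of two gradings in $HF_{\rm red}(Y)$. This bounds $g$. ∎

## 3. Four quoted results

Write $N(\gamma)$ for a Dehn filling and $\Delta$ for the distance between slopes.

**(T1) (Gabai, Lackenby.)** *Let $N$ be compact and irreducible with toral boundary. Let $T\subset\partial N$ be a component such that every torus cobounding a submanifold with $T$ is boundary-parallel. For $0\ne z\in H_2(N,\partial N-T)$ there is a slope $\sigma$ on $T$ such that:*

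*(a) every filling of $T$ along a slope other than $\sigma$ is irreducible and preserves the Thurston norm of $z$;*

*(b) a connected orientable essential surface $Q$ with $t>0$ boundary curves of slope $a$ on $T$ satisfies $\Delta(a,\sigma)\,t\le-\chi(Q)$.*

Part (a) is [Gb, Theorem 1.8]. Part (b) is the index estimate proving [La1, Theorem 1.4], which we recall. Gabai's hierarchy avoids $T$ and ends with a copy of $T\times I$ having at least two sutures of slope $\sigma$. Since $Q$ is essential, its arcs in an annulus $\sigma\times I$ cannot return to $T$. So each suture is crossed at least $\Delta(a,\sigma)t$ times. Scharlemann's index [Sc, §7] starts at $-2\chi(Q)$ and does not increase along the hierarchy.

**(T2) (Wu [Wu]; [CGLS, Theorem 2.4.3].)** *Let $X\ne T^2\times I$ be irreducible, $T$ a boundary torus, and $\Sigma\subset\partial X-T$ an incompressible surface. If no incompressible annulus joins $\Sigma$ to $T$, then any two slopes whose fillings compress $\Sigma$ have distance at most 1. If such an annulus has slope $s$ on $T$, then every slope whose filling compresses $\Sigma$ has distance at most 1 from $s$.*

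Let $\mathcal P\subset\partial C$ be a union of annuli and tori. The pair $(C,\mathcal P)$ is *pared* if $C$ is irreducible with nonabelian fundamental group, $\mathcal P$ is $\pi_1$-injective, and there is no essential singular torus or essential singular annulus with ends in $\mathcal P$. Here essential means $\pi_1$-injective and not homotopic into $\mathcal P$.

**(T3) (Realisation [NS, Oh] and the ending lamination theorem [BCM, Bo2].)** *Let $(C,\mathcal P)$ be compact and pared. Give each component of $\partial C-\mathcal P$ a conformal structure or a minimal filling lamination. Exclude the following two cases:*

*(i) one of the laminations lies in a Hausdorff limit of boundaries of compressing discs;*

*(ii) $(C,\mathcal P)$ is an $I$-bundle, every component has a lamination, and the bundle involution preserves their union.*

*Then these data are the end invariants of a hyperbolic structure with parabolic locus $\mathcal P$. Moreover, ends with the same invariant have bilipschitz homeomorphic neighbourhoods, including the adjacent cusps.*

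**(T4) (Gromov [Gr, 6.8.M]; see also [Bo1].)** *For every $C$ there are $A,C',\delta$ with the following property. Suppose that in a complete simply connected Riemannian manifold, every loop of filling area at most $A$ has filling area at most $C(\mathrm{length}+1)$. Then every loop has filling area at most $C'(\mathrm{length}+1)$, and the manifold is $\delta$-hyperbolic.*

A Riemannian manifold satisfies **(LI)** if, for some $C$, every null-homotopic loop of length $L$ bounds a disc of area at most $CL$.

## 4. The geometric limit

Until §9, fix $g$ and a slope $\beta=p/q$ with $|p|,q\ge2$. Let $K_n$ be distinct hyperbolic knots of genus at most $g$, with complements $M_n$, meridian $\mu$ and longitude $\lambda$. We write $\{\gamma,\gamma'\}=\{\mu,\beta\}$, in either order.

On the maximal cusp, $\mu$ has length at most $6$ and $\lambda$ has length at most $6(2g-1)$ [Ag, La2]. Every slope has length at least $1$. So, with basepoints on the cusp tori, $M_n$ converges geometrically to a hyperbolic manifold $M$ with a distinguished rank-two cusp.

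Let $M^0$ be $M$ with small neighbourhoods of all cusps removed, and let $T$ be the distinguished boundary torus. Give $M(\gamma)$ a metric that agrees with that of $M$ outside the filling solid torus.

The manifold $M(\gamma)$ is noncompact. Otherwise $M$ would have finite volume and one cusp, so $M_n\cong M$ for large $n$, contrary to [GL2].

**Lemma 4.1.**

1. *A loop in $\partial M^0-T$ has linking number zero with $K_n$ for large $n$.*
2. *$\lambda$ is homologous in $M^0$ to a cycle in $\partial M^0-T$.*

*Proof.* Pleat a minimal genus Seifert surface $F_n$. Its area is at most $2\pi(2g-1)$.

(1) An essential loop of this kind lies in a Margulis tube of $M_n$ whose radius $r_n$ tends to infinity. A surface with nonzero algebraic intersection with the core has area at least $2\pi(\cosh r_n-1)$.

(2) The thick part of $F_n$ adjacent to its cusp stays a bounded distance from the basepoint. So the pleated maps converge on the corresponding component of the Deligne–Mumford limit of the $F_n$. Pinched curves map to parabolics of $M$. None lies in the cusp $T$, because $F_n$ has no accidental parabolics [Fe]. ∎

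For a compact connected submanifold $X\subset M^0$ containing $T$, write $\Sigma$ for its frontier, $Z$ for the closure of its complement, and $\mathcal P=(X\cap\partial M^0)-T$. Call $X$ **admissible** if:

- $X$ meets each component of $\partial M^0$ in the empty set, a whole torus, or one core annulus;
- each component of $\Sigma$ is incompressible and has $\chi<0$, and no component of $Z$ is compact;
- $\lambda$ lies in the image of $H_1(\mathcal P;\mathbb Q)\to H_1(X;\mathbb Q)$.

Then $(X,\mathcal P\cup T)$ is pared. The kernel of $H_1(\partial X)\to H_1(X)$ is isotropic for the intersection form. Hence:

$$\text{a class in }H_1(T)\text{ homologous in }X\text{ to a cycle in }\Sigma\text{ is a multiple of }\lambda.\tag{4.1}$$

**Lemma 4.2.** *Admissible submanifolds exist, and can be chosen to contain a given compact connected incompressible surface meeting $T$. Given an admissible $X$ and finitely many $\pi_1$-injective singular annuli from $X$ to $X\cup\partial M^0$, some admissible $X'\supset X$ contains these annuli up to homotopy rel boundary.*

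*Proof.* Start with a compact submanifold satisfying the first condition and containing the given objects and a homology from Lemma 4.1(2). Compress its frontier as far as possible, keeping the component that contains $T$.

Inward compressing discs can be isotoped off $X$ and off the given surface, and the annuli can be homotoped off these discs. Cutting along a disc is injective on $H_1$, so the third condition persists.

Finally, add all compact complementary components. A remaining frontier component with $\chi\ge0$ would force the result to be $T\times I$, violating the third condition. ∎

Fix an admissible $X$, and put $\Gamma=\pi_1M$ and $H=\pi_1X$. Define
$$H^+=\langle\, h\in\Gamma: H\cap hHh^{-1}\neq1\,\rangle .$$
Call two lifts of components of $\Sigma$ **linked** if they bound the same lift of a component of $Z$ and their stabilisers intersect nontrivially. In particular, each lift is linked to itself.

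**Lemma 4.3.** *$H^+$ is finitely generated. It is generated by $H$ and the elements $h$ for which $\widetilde X$ and $h\widetilde X$ have linked frontier components.*

*Proof.* An element fixing two vertices of the tree dual to $\Sigma$ fixes the path between them. This gives the second statement.

Let $R$ be a component of $\Sigma$, and take the cover of the adjacent component of $Z$ with group $\pi_1R$. By the relative core theorem [McC], compact essential pieces of finitely many other lifts of $\Sigma$ lie, together with $R$, in the boundary of a compact core. This core is $R\times I$, so those pieces embed disjointly in $R$.

Consequently, up to $\Gamma$, only finitely many linked pairs have nonabelian common stabiliser. The cyclic common stabilisers fall into finitely many conjugacy classes in each $\pi_1R$.

Suppose two linked pairs have cyclic common stabilisers that give the same conjugacy classes on both sides. After translation, they have the same first member and the same common stabiliser $\langle c\rangle$. Their second members then differ by an element of the centraliser of $c$. This centraliser is finitely generated and lies in $H^+$. So $H^+$ is generated by $H$, finitely many further elements, and finitely many centralisers. ∎

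**Lemma 4.4.** *Suppose $X(\gamma)$ is irreducible and $\Sigma$ is incompressible in it. There is an admissible $X'\supset X$ such that every essential singular torus or properly mapped annulus in $M^0(\gamma)$ is homotopic into $(X'(\gamma),\mathcal P')$.*

*Proof.* The group $H$ has finitely many conjugacy classes of maximal parabolic subgroups. By Lemmas 4.2 and 4.3, choose $X'$ with $\pi_1X'\supset H^+$ and containing an annulus from each such class to its cusp.

Make the torus or annulus meet $\Sigma$ in essential curves. It cannot lie in $Z$. So each of its pieces in $Z$ is an annulus from $\Sigma$ to $\Sigma$, or from $\Sigma$ to a cusp. Each such piece is homotopic into $X'$, fixing its ends on $\Sigma$. ∎

Let $Q\subset M^0$ be a compact connected orientable essential surface with $t>0$ boundary curves of slope $\gamma$ on $T$. Write $\widehat Q$ for the result of capping these curves. Call $Q$ a **small surface for $\gamma$** if $\chi(\widehat Q)\ge0$.

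**Corollary 4.5.** *If $\gamma$ has no small surface, then $(X(\gamma),\mathcal P)$ is pared. If in addition $\Sigma$ is incompressible in $X(\gamma)$, then $M^0(\gamma)$ is pared relative to its boundary.*

*Proof.* If $(X(\gamma),\mathcal P)$ is not pared, it contains an embedded essential sphere, torus, disc or annulus, with any boundary in $\mathcal P$. Minimising its intersection with the filling core gives a small surface. For the second statement, apply this to the $X'$ of Lemma 4.4. ∎

## 5. The two fillings cannot both degenerate

A **reducing surface** in $X(\gamma)$ is an embedded surface $E$ of one of three kinds:

- an essential sphere;
- a disc whose boundary is essential in $\Sigma$ or in $\mathcal P$;
- an annulus with both ends in $\Sigma$ or both in $\mathcal P$, whose ends are essential and are not homotopic in $X$ as unoriented curves.

**Lemma 5.1.** *Let $E$ be a reducing surface in $X(\gamma)$. Let $Q\subset X$ be connected, orientable, incompressible and not boundary-parallel. Suppose $Q$ has $t>0$ boundary curves of slope $\gamma'$ on $T$, and its other boundary curves lie in $\Sigma$ or $\mathcal P$. Then*
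$$t\le-\chi(\widehat Q)+|\partial E\cap\partial Q\cap\Sigma| .$$
*In particular, $X$ contains no small surface for $\gamma'$.*

*Proof.* To each non-torus component of $\partial X$, glue a hyperbolic manifold with connected totally geodesic boundary and two cusps [My]. Drill out the cores of the annuli of $\mathcal P$.

The added pieces are acylindrical. So the result $X^*$ is irreducible and atoroidal, $\pi_1X$ injects, and curves in $X$ are homotopic in $X^*$ only if they are homotopic in $X$. Either $\Sigma=\emptyset$ and $X^*=X$, or $X^*$ has at least three boundary tori.

Now drill out $\partial E\cap\Sigma$, and also a copy of $\partial Q\cap\Sigma$ pushed slightly outside $X$. The resulting manifold $N$ is irreducible, since the drilled curves are essential. A torus cobounding with $T$ in $N$ also does so in $X^*$, and so is boundary-parallel. Thus (T1) applies to $N$.

We find a class $z$ whose slope $\sigma$ in (T1) is $\gamma$.

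Suppose $E$ is a disc or annulus. Its algebraic intersection with the filling core is zero, by (4.1) or Lemma 4.1(1). So it defines a class $z\in H_2(N,\partial N-T)$ of norm zero in $N(\gamma)$. The class has positive norm in $N$. Indeed, a norm-zero representative would contain a chain of annuli from one component of $\partial E$ to another, making them homotopic. Hence $\sigma=\gamma$.

Suppose $E$ is a sphere. Then $N(\gamma)$ is reducible, so any $z\ne0$ will do. Such a class exists if $N$ has at least three boundary tori. Otherwise $N=X$ has two. The kernel of $H_1(\partial N)\to H_1(N)$ then has rank two, and by Lemma 4.1(1) none of its elements involves $\mu$. So it has a nonzero element supported off $T$, which gives $z$.

Extend $Q$ to the drilled copy of its boundary, puncture it at $\partial E\cap\Sigma$, and compress. Compressions can only remove these new punctures. We get an essential surface $Q'\subset N$ with the same $t$. By (T1)(b),
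$$2t\le-\chi(Q')\le t-\chi(\widehat Q)+|\partial E\cap\partial Q\cap\Sigma|.\qquad∎$$

**Lemma 5.2.** *$\Sigma$ is incompressible in at least one of $X(\mu)$ and $X(\beta)$.*

*Proof.* By (4.1), an incompressible annulus from $\Sigma$ to $T$ has slope $\lambda$. Apply (T2), using $\Delta(\mu,\beta)=q\ge2$ and $\Delta(\lambda,\beta)=|p|\ge2$. ∎

**Lemma 5.3.** *Let $W\subset X(\gamma)$ be a $\pi_1$-injective $I$-bundle whose horizontal boundary $\Sigma'$ is a union of components of $\Sigma$. Let $\nu$ be a measured lamination that is minimal and filling on each component of $\Sigma'$, with support preserved by the bundle involution.*

1. *$W$ contains vertical reducing annuli $E$ with $i(\partial E,\nu)$ arbitrarily small.*
2. *Suppose $W=X(\gamma)$. Let $\widehat Q_k$ be essential vertical annuli with boundary lengths $\ell_k\to\infty$ and $\partial\widehat Q_k/\ell_k\to\nu$. Isotope them to meet the filling core minimally, in $t_k$ points. Then $\liminf t_k/\ell_k>0$.*

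*Proof.* Let $R$ be a component of $\Sigma'$. We claim that no component $V$ of the characteristic submanifold of $(X,\Sigma\cup T)$ contains all of $R$.

Such a $V$ would be an $I$-bundle. Non-peripheral curves of $R$ cannot be homotoped out of $W$, so the horizontal boundary of $V$ would lie in $\Sigma'$. By Euler characteristic it would equal $\Sigma'$. Since $X$ is pared, the vertical annuli of $V$ would be parallel into $\mathcal P$. Then $X\cong V$, which has no boundary torus. This proves the claim.

Hence $R$ contains a non-peripheral curve $d_R$ that misses every essential annulus of $(X,\Sigma\cup T)$, up to isotopy. Since $\nu$ fills, $i(\cdot,\nu)$ is bounded below on non-peripheral curves missing $d_R$.

(1) The lamination descends to a filling lamination on the base surface of $W$. First returns to a short transversal give one-vertex filling graphs in the base, with boundedly many edges, each of arbitrarily small measure. There are finitely many such graphs up to homeomorphism. So every topological type of curve has representatives of arbitrarily small measure.

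The base is neither a pair of pants nor a twice-holed projective plane, since these carry no filling lamination. So it contains a two-sided non-peripheral essential curve that bounds no Möbius band. Over a representative of small measure, the vertical annulus has non-parallel ends that cross the curves $d_R$. These ends are not homotopic in $X$.

(2) By minimality, $Q_k=\widehat Q_k\cap X$ is incompressible and is boundary-incompressible along $\Sigma\cup T$. Write a least-weight normal representative as a sum of fundamental surfaces. All summands are essential [Ma, Theorem 4.1.36]. The sum of those with $\chi=0$ misses $d_R$ up to isotopy. At most $|\chi(Q_k)|=t_k$ summands remain. Thus $i(\partial Q_k,d_R)\le Ct_k$. Divide by $\ell_k$ and use $i(\nu,d_R)>0$. ∎

## 6. A gluing theorem

We now replace $X$ by another compact piece.

Let $Z'$ be a union of components of $Z$, with frontier $\Sigma'$. Assume that the components of $\partial X$ meeting $\Sigma'$ meet $\Sigma$ only in $\Sigma'$. Let $W$ be a compact connected manifold whose boundary consists of copies of those components, together with some tori. Glue $W$ to $Z'$ along $\Sigma'$ and attach hyperbolic cusps. Call the result $M'$. Its metric is that of $M$ on $Z'$ and is arbitrary on $W$. The main example is $W=X(\gamma)$, giving $M'=M(\gamma)$.

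Call $M'$ **symmetric** if $W$ is an $I$-bundle with horizontal boundary $\Sigma'$, each component of $Z'$ is a product neighbourhood of a degenerate end, and the bundle involution preserves the union of the ending laminations.

**Proposition 6.1.** *Suppose $\Sigma'$ is incompressible in $W$, and $W\cup Z'$ is pared relative to its boundary. Then $M'$ is symmetric or satisfies (LI).*

In metric arguments we extend the pieces into the cusps. A rank-two cusp goes with the piece containing its torus. Write a rank-one cusp met by $X$ as $\{z\ge1\}/(x\sim x+c)$, with $X$ meeting its boundary in $|y|\le1$. We assign the wedge $|y|\le z$ to $X$, and to $W$. Then $\Sigma$ is bilipschitz to a finite-area hyperbolic surface and has a bilipschitz bicollar.

*Proof.* **Step 1: a model with finitely generated fundamental group.**

Let $M^+$ be the cover of $M$ with group $H^+$. It contains a copy of $X$. Call the components of the preimage of $Z$ adjacent to this copy *near*. The definition of $H^+$ gives the following property.

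> $(*)$ If one of two linked lifts projects to the frontier of this copy of $X$, then so does the other.

Let $M^\dagger$ be the union of $W$ and the components of $M^+-X$ adjacent to $\Sigma'$.

By Lemma 4.3, $X$ and the near pieces carry $H^+$. So each component of the rest of $M^+$ deformation retracts to its frontier. This gives a $\pi_1$-injective map $\rho:M^\dagger\to M'$. It is the identity on $W$, is the covering map on near pieces, and sends everything else into $Z'$.

We claim that $M^\dagger$ is bilipschitz to a hyperbolic manifold unless $M'$ is symmetric. By Lemma 4.3 and tameness, $M^\dagger$ has a relative compact core $C^\dagger$ whose ends are ends of $M^+$. We check the hypotheses of (T3).

*The core is pared.* Make a $\pi_1$-injective torus, or annulus with ends on cusps, meet all lifts of $\Sigma$ essentially. If it misses $W$, it is inessential because $M^+$ is hyperbolic. If it meets $W$, then by $(*)$ it stays in $W$ and the near pieces. There $\rho$ lifts to an embedding of universal covers, so it is inessential because $W\cup Z'$ is pared.

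*Case (i) of (T3) does not occur.* Since $\Sigma$ is incompressible, $H$ has no free splitting relative to its parabolics. Neither does $H^+$: in such a splitting, each generator $h$ with $H\cap hHh^{-1}\ne1$ fixes the vertex fixed by $H$. So the ends of $M^+$ are incompressible. They remain so in $M^\dagger$, since a compressing disc can be isotoped off $\Sigma'$.

*Case (ii) makes $M'$ symmetric.* In this case $\Sigma'$ is horizontal in the $I$-bundle $C^\dagger$, so $W$ is an $I$-bundle. Its complementary components are noncompact, so they are product degenerate ends. By the covering theorem [Ca], each finitely covers an end of $M$. The group of that end commensurates the group of a component of $\Sigma'$, and so lies in $H^+$. Hence the covering has degree one, and $M'$ is symmetric.

Assume from now on that $M'$ is not symmetric. Straightening in the hyperbolic metric gives:

> $(**)$ A compact planar surface mapped to $M^\dagger$, with $m$ boundary curves of total length $b$, is homotopic rel boundary to one of area at most $C(b+m)$.

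Moreover, $W$ and $Z'$ satisfy (LI). To see this, fill a loop in $M^\dagger$ or $M$ respectively. By the coarea formula, the disc meets some parallel copy of $\Sigma$ in curves of length at most a constant times its area. Refill the outermost such curves in $\Sigma$, which satisfies (LI).

**Step 2: shortening a disc.**

Let $c$ be a null-homotopic loop in $M'$ of length $L$. After a homotopy of area at most $CL$, it has length at most $CL$ and meets the bicollar of $\Sigma'$ in at most $CL$ fibres.

Among discs filling $c$, choose one for which the total length $\ell$ of its intersection with $\Sigma'$ is within $L$ of the infimum. Closed curves of intersection can be removed, so the intersection consists of at most $CL$ arcs. These cut the disc into polygons mapping to $W$ or to $Z'$. By (LI) for these pieces, we may assume that the total area is at most $C(\ell+L)$. It remains to show $\ell\le CL$.

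Fix a large number $D$. Constants written $C$ do not depend on $D$.

Give each $Z'$-polygon a polyhedral metric approximating the pulled-back metric, and let $d$ be the distance to its boundary. By the coarea formula there is $r\in[D,2D]$ such that, summing over all these polygons,
$$\operatorname{length}\{d=r\}\le C(\ell+L)/D.$$

Divide each $Z'$-polygon into the Voronoi cells of its sides. Suppose two cells share points with $d\le r$, and take the first and last such points. The shortest segments from these points to the two sides bound a *band*, possibly degenerate. Its two ends have length at most $2r$.

The bands have disjoint interiors, and by planarity there are at most $CL$ of them. Call a band *linking* if its two sides lie on linked lifts of $\Sigma'$. We bound the other parts of the intersection arcs, up to homotopy in $Z'$ rel endpoints.

- **A subarc between consecutive bands.** The frontier of its cell has $d>r$ between those bands. So the subarc is homotopic to two segments of length at most $r$ and a part of $\{d=r\}$. Different subarcs use disjoint parts of this level set.
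- **The side of a band whose other side lies on $c$.** It is homotopic to a path of length at most $4r$ plus the length of that other side.
- **The side of a band between unlinked lifts.** It is homotopic to a path of length at most $C(D)$. Indeed, arcs of length at most $4D$ between distinct lifts project into a compact set, since deep in a cusp each component of $Z'$ has only one side on $\Sigma'$. So, for a given pair of lifts, the endpoints of such arcs lie in a set that is uniformly cocompact under the common stabiliser. Here that stabiliser is trivial.

Let $S$ be the union of the $W$-polygons and the linking bands. It is planar and has at most $CL$ boundary components. By $(*)$, it lifts through $\rho$ to $M^\dagger$. Extend it by the homotopies just described, which lift to near pieces. Its boundary then has length at most
$$C(\ell+L)/D+C(D)L.$$

By $(**)$, it is homotopic rel boundary to a map whose area satisfies a bound of the same form. By the coarea formula, so does the length of its intersection with a parallel copy of $\Sigma'$ on the $W$ side. Apply $\rho$ and glue back the rest of the disc, which maps into $Z'$. By the choice of $\ell$,
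$$\ell\le C(\ell+L)/D+C(D)L.$$
Taking $D>2C$ completes the proof. ∎

## 7. From the limit back to the sequence

**Proposition 7.1.** *Let closed Riemannian 3-manifolds $Y_n$ converge smoothly, with basepoints, to a manifold $M'$ satisfying (LI). Let $B\subset M'$ be compact, with images $B_n\subset Y_n$. Suppose $M'-B$ and $Y_n-B_n$ embed isometrically in complete 3-manifolds $V$ and $V_n$ with curvature in $[-2,-\frac12]$. Then:*

1. *For large $n$, the universal covers of the $Y_n$ are $\delta$-hyperbolic, with $\delta$ independent of $n$.*
2. *For large $n$, a null-homotopic loop of length at most $L$ in $Y_n$ bounds a disc of diameter at most $D(L)$, independent of $n$.*
3. *Each essential loop of $M'$ is essential in $Y_n$ for large $n$.*

*Proof.* Choose $\epsilon$ much smaller than the injectivity radius on the unit neighbourhood of $B$. Call a loop of length less than $2\epsilon$ *thin* if it lies outside this neighbourhood and is essential in $V$, or in $V_n$. Other loops of this length bound small discs nearby, and we say that we *cap* them.

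Thin loops are essential in $M'$. Otherwise (LI) gives a disc of area at most $2C\epsilon$. By the coarea formula, we could cap it off within the unit neighbourhood of $B$, obtaining a null-homotopy in $V$.

We use the following consequence of the coarea formula. Given a disc of area at most $A$ and a distance function, every interval of length $2A/\epsilon$ contains a level meeting the disc in total length less than $\epsilon$.

Fix $A$. For large $n$, no thin loop in $Y_n$ bounds a disc of area at most $A$. If one did, cut the disc along such a level of the distance to the basepoint. Choose the level at bounded radius, beyond $B_n$, and missing the boundary loop. Take an innermost thin curve, possibly the boundary, and cap the cut curves inside it. The resulting disc lies either in $V_n$ or in a bounded region identified with part of $M'$. Both are impossible.

It follows that a disc of area at most $A$ can be capped off within distance $2A/\epsilon+1$ of its boundary.

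Now take a loop of filling area at most $A$ and length $L\le A$. If it is far from $B_n$, it is null-homotopic in $V_n$, and coning gives area at most $2L$. Otherwise it is null-homotopic in $M'$. Such loops form a compact family, so fillings of area at most $CL+1$ can be chosen in one compact set. These transfer to $Y_n$ for large $n$.

The resulting linear constant does not depend on $A$. Thus (T4) gives (1) and a uniform linear isoperimetric inequality. Capping off gives (2), and (2) gives (3). ∎

The filled manifolds $S^3_\gamma(K_n)$, with the metric of $M_n$ outside the filling solid torus, converge to $M(\gamma)$. Since $S^3$ is simply connected, we obtain:

$$\text{if }\pi_1M(\mu)\ne1,\text{ then }M(\mu)\text{ does not satisfy (LI).}\tag{7.1}$$

## 8. The filling $M(\beta)$ satisfies (LI)

**Lemma 8.1.** *If $M(\gamma)$ is symmetric, then $M(\gamma')$ is bilipschitz to a non-elementary hyperbolic manifold.*

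*Proof.* Here $M^0$ is $X$ together with product degenerate ends. By Lemmas 5.3(1) and 5.1, $\gamma'$ has no small surface. So $(X(\gamma'),\mathcal P)$ is pared.

Choose vertical annuli $\widehat Q_k\subset X(\gamma)$ whose normalised boundaries converge to a measure $\nu$ on the ending laminations. If $E\subset X(\gamma')$ is a reducing surface with boundary in $\Sigma$, then Lemma 5.1 gives $t_k\le i(\partial E,\partial\widehat Q_k)$. By Lemma 5.3(2), there is $\eta>0$ with
$$i(\partial E,\nu)\ge\eta\quad\text{for all such }E.\tag{8.1}$$
By Lemma 5.3(1), this excludes case (ii) of (T3) for $X(\gamma')$.

We exclude case (i) by the usual disc surgery argument. Suppose disc boundaries $m_k$ have a Hausdorff limit containing an ending lamination. Let $m$ be any disc boundary on the same component, and take all curves to be geodesic.

The ending lamination is minimal and filling. So the arcs of $m_k-m$ have bounded length, and their $\nu$-measures tend to zero uniformly. Surger the disc bounded by $m$ along an outermost subdisc of the disc bounded by $m_k$. One of the two resulting essential disc boundaries has measure at most $\frac12i(m,\nu)+o(1)$. Repeating this contradicts (8.1).

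Now apply (T3). ∎

**Lemma 8.2.** *The slope $\beta$ has no small surface.*

*Proof.* Suppose it has one, and choose an admissible $X$ containing it. By Lemma 5.1, $X(\mu)$ has no reducing surface, and the same holds for every larger admissible submanifold. In particular, $X(\mu)$ is irreducible, and $\Sigma$ and $\mathcal P$ are incompressible in it. Enlarge $X$ as in Lemma 4.4. We show that the meridional filling of $M_n$ cannot be $S^3$.

*The pieces.* Let $\mathcal S$ be the characteristic submanifold of $(X(\mu),\mathcal P)$, enlarged to contain a collar of $\mathcal P$. Its components are Seifert fibred. Each contains at most one component of $\mathcal P$, since a vertical annulus joining two would be reducing. A component containing an annulus of $\mathcal P$ has exactly one frontier annulus, with the same boundary. All other frontier components are tori.

Let $W$ be a component of the complement of $\mathcal S$, other than a copy of $T^2\times I$. Two such components are separated by a torus, and tori separate $S^3$. So no component of $Z$ is adjacent to two of them. Hence $W$ and its adjacent components of $Z$ form a manifold $M'$ as in §6.

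By Lemma 4.4, $\mathcal S$ encloses all essential tori and annuli of $M^0(\mu)$, so $M'$ is pared. By Lemma 5.3(1), it is not symmetric. So it satisfies (LI), by Proposition 6.1.

*Long fillings.* The components of $\mathcal P$ correspond to Margulis tubes of $M_n$ whose core lengths tend to zero. Drill out these cores. By the drilling theorem [BB], the drilled manifolds still converge to $M$.

On a torus component of $\mathcal P$, we may assume that the tube meridians are pairwise distinct. On a tube boundary containing an annulus of $\mathcal P$, every slope other than the core of that annulus has length tending to infinity. The tube meridian is such a slope, because the core of the annulus is essential in $M_n$.

Let $W_n\subset S^3$ be the union of $W$ and the adjacent components of the complement of $X(\mu)$ and the tubes. It is bounded by tori, and with cusps attached it converges to $M'$. Fill all its cusps along any slopes whose lengths tend to infinity. By the $2\pi$-theorem with curvature control [FKP], the results satisfy the hypotheses of Proposition 7.1. So they are not $S^3$ for large $n$.

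It also follows that a partial filling of $W_n$ along such slopes has incompressible boundary for large $n$. Indeed, suppose a boundary torus were compressible. Fill it along a very long slope at distance one from the compressing slope, and fill the other tori along long slopes. This kills the fundamental group of that torus, contrary to Proposition 7.1(3).

*Seifert pieces.* Consider a component $U$ of $\mathcal S$ that is not a collar and contains no annulus of $\mathcal P$. Suppose that solid tori have been attached to all but at most one of its boundary tori. At most one of these solid tori is a tube. The others come from neighbouring components treated earlier. Inductively, their meridians are distinct as $n$ varies and converge to the fibre slopes of those neighbours.

Neighbouring fibre slopes differ. So these other solid tori add exceptional fibres of unbounded order, with bounded contribution to the Euler number.

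The number of boundary tori of $U$ plus its number of exceptional fibres is at least three. So the filled $U$ can be a solid torus or $S^3$ only if a tube is present and its meridian has distance one from the fibre. The tube's contribution to the Euler number is then unbounded. Thus the filled $U$ is not $S^3$ for large $n$. If it is a solid torus, its meridians are distinct and converge to the fibre slope of $U$. This continues the induction.

A component containing an annulus of $\mathcal P$ is joined to its tube, to any other components meeting that tube, and to any adjacent solid tori already formed. No fibre is killed. So the union is a Seifert manifold with incompressible boundary, or a solid torus whose meridian is not the fibre. In the latter case the meridian has length tending to infinity.

We have now cut $S^3$ along tori into Seifert manifolds with nonempty incompressible boundary and long fillings of the $W_n$. No piece is $S^3$, and every piece has incompressible boundary. This is impossible. ∎

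**Proposition 8.3.** *$M(\beta)$ is aspherical, has nontrivial fundamental group, and satisfies (LI).*

*Proof.* By Lemma 8.1 and (7.1), $M(\beta)$ is not symmetric. If $\Sigma$ is incompressible in $X(\beta)$ for some admissible $X$, we are done by Lemma 8.2, Corollary 4.5 and Proposition 6.1.

Otherwise, every $X(\beta)$ contains a reducing disc. By Lemmas 4.2 and 5.1, $\mu$ has no small surface. By Lemma 5.2, $\Sigma$ is incompressible in $X(\mu)$. Corollary 4.5, Proposition 6.1 and (7.1) then show that $M(\mu)$ is symmetric. Apply Lemma 8.1. ∎

## 9. Proofs of the main results

**Theorem 9.1.** *Let $K_n$ be distinct hyperbolic knots of bounded genus, let $|p|,q\ge2$, and put $Y_n=S^3_{p/q}(K_n)$. Then $Y_n$ is hyperbolic for large $n$, and each homeomorphism type occurs only finitely often.*

*Proof.* Propositions 7.1 and 8.3 apply to a subsequence of any subsequence. So we may assume that $\pi_1Y_n$ is word-hyperbolic and that essential loops of $M(\beta)$ are eventually essential in $Y_n$. The $Y_n$ are irreducible [GL1].

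If $\pi_1Y_n$ were finite, then $q=2$ by [BZ], and so $p$ would be odd. A spherical 3-manifold with first homology of odd order $|p|$ has fundamental group of order at most $120|p|$. This contradicts Proposition 7.1(3), since $\pi_1M(\beta)$ is infinite. So $Y_n$ is hyperbolic for large $n$, by geometrisation.

Now suppose that all $Y_n$ are homeomorphic to a single manifold $Y$. Put $G=\pi_1Y$ and fix a one-vertex triangulation of $Y$. We use the metrics of §7. Let $d_n$ be the minimum, over points of $\widetilde Y_n$, of the largest displacement by an edge generator.

Suppose $d_n\to\infty$. Rescaling gives an action of $G$ on an $\mathbb R$-tree with no global fixed point [Pa]. If two elements fix an arc, their commutator moves points approximating its midpoint by at most $100\delta$, for large $n$. By the Margulis lemma and volume comparison, the elements moving a point this little lie in boundedly many cosets of a cyclic subgroup.

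A non-cyclic subgroup of $G$ contains a nonabelian free group. So it contains arbitrarily many commutators, no three of which lie in one coset of a cyclic subgroup. Hence arc stabilisers are cyclic. But a closed hyperbolic 3-manifold group has no such action [MS].

Thus $d_n$ is bounded. By Proposition 7.1(2), there are homotopy equivalences $h_n:Y\to Y_n$ taking the 2-skeleton to sets of uniformly bounded diameter.

As in [Co], every essential loop of $Y_n$ meets the image of the 2-skeleton. Otherwise its transverse preimage would lie in the 3-cells. Since $h_n$ has degree $\pm1$, a nonzero power of the loop would then be trivial.

However, $M(\beta)$ has essential loops outside every compact set. If not, an unbounded complementary component of a compact submanifold would lift to several disjoint unbounded sets with compact frontier in the universal cover. This cover is a contractible open 3-manifold and so has one end.

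We can therefore choose two essential loops in $M(\beta)$ that are farther apart than the diameter bound. For large $n$ they are essential in $Y_n$, and they cannot both meet the image of the 2-skeleton. This is a contradiction. ∎

**Proof of Theorem B.** An exceptional slope has length at most 6 [Ag, La2]. The cusp estimates of §4 then bound $p$ and $q$ in terms of $g$. Apply Theorem 9.1 to each of these finitely many slopes. ∎

**Proof of Theorem A.** We have $|p|=|H_1(Y)|\ge2$. For nontrivial knots, $q\le |H_1(Y)|+\dim HF_{\rm red}(Y)$ by [Ga]. So we may fix $p/q$ and argue by downward induction on $q$. Proposition 2.1 bounds the genus. This deals with torus knots, and Theorem 9.1 deals with hyperbolic knots.

Let $K$ be a satellite knot, and let $N$ be the JSJ piece of its exterior containing the boundary. The rest of the exterior consists of nontrivial knot exteriors $E_1,\dots,E_s$. The piece $N$ is the exterior of a link $K_0\cup U$, where $U$ is an $s$-component unlink. It is a cable space, a composing space, or hyperbolic [Bu].

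Suppose $K$ is an $(a,b)$-cable of $K'$ with $|p-qab|=1$. Then $Y=S^3_{p/(qb^2)}(K')$. The bound on denominators and the induction leave finitely many choices of $b$, $a$ and $K'$.

In all other cases $N(\beta)$ has incompressible boundary. For hyperbolic $N$ this follows from (T2), since $N(\mu)$ has compressible boundary. So the tori $\partial E_i$ are incompressible in $Y$. By the JSJ theorem, $Y$ has only finitely many decompositions $N(\beta)\cup E_1\cup\dots\cup E_s$ of this kind, up to homeomorphism. Fix one. This also fixes the meridian and longitude on each $\partial E_i$ [GL2].

If $N$ is a composing space, there are now finitely many $K$. If it is a cable space, the genus bound leaves finitely many.

Suppose $N$ is hyperbolic. Performing $1/m$-surgery on every component of $U$ turns $K_0$ into a knot $K^m\subset S^3$. The slope $\beta$ becomes $p_m/q$, where
$$p_m=p-mq\sum_i\operatorname{lk}(K_0,U_i)^2.$$
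The manifold $S^3_{p_m/q}(K^m)$ is a filling of $N(\beta)$, so it depends only on $m$ and the fixed decomposition.

By Hodgson and Kerckhoff [HK], for all but a bounded number of $m$, the knot $K^m$ is hyperbolic and the filling cores are geodesics of total length less than 1. The bound depends only on $s$. Also, $|p_m|\ge2$ for all but at most two values of $m$. So a suitable $m$ can be chosen from a fixed finite set.

The hyperbolic case now gives finitely many $K^m$. Each has finitely many geodesics of length less than 1. Hence there are finitely many links $K_0\cup U$, and finitely many $K$. ∎

**Proof of Corollary C.** By the Montesinos trick, an unknotting crossing circle presents the double branched cover of $k$ as $\pm\det(k)/2$-surgery on a knot $K$ with a strong inversion. The knot, the inversion and the slope determine the pair consisting of $k$ and the crossing circle, up to homeomorphism and finitely many choices. Theorem A gives finitely many $K$. Each has finitely many strong inversions up to conjugacy [Ko]. ∎
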